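\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{^{\top}}

\begin{document}

\title{Near-Linear Mixing of Glauber Dynamics for the Hard-core Model\\ on $G(n,d/n)$ at Constant Fugacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $\lambda_0>0$ such that, for every $d>0$ and every fugacity $\lambda\le\lambda_0$, Glauber dynamics for the hard-core model on a typical instance of $G(n,d/n)$ has relaxation time $O(n)$ and mixing time $O(n\log^2 n)$. For large $d$ this range is optimal up to a constant factor, since the mixing time is exponential for $\lambda>1$. We also obtain mixing time $n(\log n)^{O(1)}$ for every $d>1$ throughout the uniqueness region $\lambda<\lambda_c(d)=d^d/(d-1)^{d+1}$.

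Efthymiou and Feng proved the bound $n^{1+O(1/\log\log n)}$ for $\lambda<\lambda_c(d)\sim e/d$, and conjectured that both the bound and the range are tight. Our results disprove both conjectures. They also pass the barrier $\lambda=O(d^{-1/2})$ of the methods based on the least eigenvalue of the graph.
\end{abstract}

\maketitle

\section{Introduction}

The hard-core model with fugacity $\lambda>0$ gives each independent set $\eta$ of a graph a probability proportional to $\lambda^{|\eta|}$. We ask how quickly Glauber dynamics samples from it when the graph is $G(n,d/n)$ and $d$ is fixed. The maximum degree of this graph grows with $n$, so the theory for bounded degrees \cite{CLV21} does not apply, and one looks for conditions in terms of $d$ alone.

The first such condition is the tree uniqueness bound $\lambda<\lambda_c(d)=d^d/(d-1)^{d+1}$. In this region Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite{BGGS} gave a sampler that runs in time $n^{1+\theta}$ for any fixed $\theta>0$. Efthymiou and Feng \cite{EF} then showed that Glauber dynamics itself mixes in time $n^{1+O(1/\log\log n)}$. They conjectured that this bound is tight, and that only weaker guarantees are possible above $\lambda_c(d)$. For the Ising model, a lower bound of this form is caused by large stars \cite{MS}. That obstruction does not carry over to the hard-core model, where an occupied vertex is vacated at a rate that does not depend on its degree; compare \cite{EHSV}.

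Beyond uniqueness, Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ} proved $O(n^2)$ mixing on random $d$-regular graphs for $\lambda<1/(2\sqrt{d-1}-1)$, using the least eigenvalue of the graph. G\"obel et al.\ \cite{GJMPPS} reproved this by a Bochner identity. Schiller \cite{Sch} extended the Bochner method to $G(n,d/n)$, with mixing time $n^{2+o_d(1)}$ for colourings. That paper is also listed under a title that announces a hard-core result beyond uniqueness, whose statement we have not seen. Its criterion is again a least eigenvalue of order $-\sqrt d$, which for the hard-core model corresponds to $\lambda=O(d^{-1/2})$. For recent work beyond uniqueness on zero-freeness and on sampling colourings, see \cite{CWZ,GZ}.

Here we prove $O(n\log^2n)$ mixing for all $\lambda\le\lambda_0$, where $\lambda_0$ \emph{does not depend on $d$}. On the $d$-regular tree, a constant fugacity corresponds to density $(1+o_d(1))\log d/d$. This is twice the density at $\lambda=d^{-1/2}$, and it is the density at which the independent sets of the random graph shatter \cite{COE}. We also show that mixing is exponentially slow for $\lambda>1$ and large $d$. So the threshold for rapid mixing from the worst initial state is of order one. For small $d$, where $\lambda_c(d)$ may exceed $\lambda_0$, a separate argument gives $n(\log n)^{O(1)}$ in the whole uniqueness region.

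Two gaps remain. Our upper bound is a factor $\log n$ above the trivial lower bound, and we do not locate the threshold within $[\lambda_0,1]$.

\section{Results}

Let $\mu$ be the hard-core model with fugacity $\lambda$ on $G=(V,E)$, where $|V|=n$. A step of Glauber dynamics picks a uniformly random vertex and resamples its state from $\mu$, given the states of all other vertices. The mixing time $T_{\rm mix}$ is the number of steps needed to come within total variation distance $1/(2e)$ of $\mu$ from the worst initial state. The relaxation time $T_{\rm rel}$ is the inverse spectral gap. ``W.h.p.'' means with probability $1-o(1)$ as $n\to\infty$, with $d$ and $\lambda$ fixed.

\subsection{Rapid Mixing}

\begin{theorem}\label{thm:main}
There is an absolute constant $\lambda_0>0$ with the following property. For all $d>0$ and $0<\lambda\le\lambda_0$ there is $C_*=C_*(d,\lambda)$ such that, w.h.p.\ over $G\sim G(n,d/n)$,
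\[
T_{\rm rel}\le 4n\qquad\text{and}\qquad T_{\rm mix}\le C_*\,n\log^2 n .
\]
\end{theorem}

The graph has $\Theta(n)$ isolated vertices, so $T_{\rm rel}=\Omega(n)$ and $T_{\rm mix}=\Omega(n\log n)$. For large $d$, Theorem~\ref{thm:main} contains the whole range of \cite{EF}. The next theorem improves the bound of \cite{EF} for every $d>1$.

\begin{theorem}\label{thm:uniq}
For all $d>1$ and $0<\lambda<\lambda_c(d)$ there is $C_*=C_*(d,\lambda)$ such that, w.h.p.\ over $G\sim G(n,d/n)$, we have $T_{\rm mix}\le n(\log n)^{C_*}$.
\end{theorem}

\subsection{Slow Mixing}

\begin{theorem}\label{thm:slow}
For every $\lambda>1$ and every $d\ge d_0(\lambda)$, w.h.p.\ over $G\sim G(n,d/n)$, we have $T_{\rm mix}=e^{\Omega(n)}$.
\end{theorem}

Coja-Oghlan and Efthymiou \cite{COE} proved slow mixing when the typical density exceeds $(1+\eps_d)\log d/d$. Theorem~\ref{thm:slow} shows that a constant fugacity is enough. Its proof is in Section~\ref{sec:slow}.

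\subsubsection*{Notation}
We write $A$ for the adjacency matrix, $N[v]=N(v)\cup\{v\}$, $\deg_S(v)=|N(v)\cap S|$ and $e(S,S')=\sum_{v\in S}\deg_{S'}(v)$. Throughout,
\[
\ell=1+\log(1+d).
\]
The letter $C$ denotes absolute constants and $C_*$ denotes constants depending on $d$ and $\lambda$. Both may change from line to line. Labels (G1)--(G6) refer to the properties of $G(n,d/n)$ proved in Appendix~\ref{app}.

Let $\pi$ be a hard-core model with vertex fugacities $\lambda_v$. A vertex $v$ is \emph{free} in $\eta$ if $N[v]\cap\eta=\emptyset$, and $F=F(\eta)$ is the set of free vertices. For $v\in F$ put $\nabla_vf=f(\eta+v)-f(\eta)$. The Dirichlet form is
\begin{equation}\label{eq:dir}
\cE_\pi(f)=\sum_v\lambda_v\,\pi\big(\one_{v\in F}(\nabla_vf)^2\big)=\sum_v\pi\big(\one_{v\in\eta}(f(\eta)-f(\eta-v))^2\big).
\end{equation}
We say that $\pi$ satisfies $\mathrm{PI}(K)$ if $\Var_\pi f\le K\cE_\pi(f)$ for all $f$, and $\mathrm{LSI}(K)$ if $\Ent_\pi(f^2)\le K\cE_\pi(f)$ for all $f$. Here $\Ent_\pi g=\pi(g\log g)-\pi(g)\log\pi(g)$. Both inequalities pass to products with the same constant. We use two more standard facts, from \cite[Corollary A.4]{DS} and \cite{Rot} respectively:
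\begin{align}
\Ent_\pi(f^2)&\le(2+\log\pi_{\min}^{-1})\Var_\pi f,\label{eq:DS}\\
\Ent_\pi(f^2)&\le\Ent_\pi\big((f-\pi(f))^2\big)+2\Var_\pi f.\label{eq:Rot}
\end{align}

\subsection{Entropy Tensorisation for Rapid Mixing}

Both upper bounds come from the following result.

\begin{theorem}\label{thm:LSI}
W.h.p.\ over $G\sim G(n,d/n)$ the following hold.
\begin{enumerate}
\item[(a)] If $\lambda\le\lambda_0$, then $\mu$ satisfies $\mathrm{PI}(2)$ and $\mathrm{LSI}(C_*\log n)$.
\item[(b)] If $d>1$ and $\lambda<\lambda_c(d)$, then $\mu$ satisfies $\mathrm{LSI}((\log n)^{C_*})$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:uniq}]
Let $\Var_v$ and $\Ent_v$ be taken conditionally on all vertices but $v$. Then $\cE_\mu(f)=(1+\lambda)\sum_v\mu(\Var_vf)$, so $\mathrm{PI}(2)$ gives $T_{\rm rel}\le2(1+\lambda)n$. Since $\Var_v\sqrt g\le\Ent_vg$, $\mathrm{LSI}(K)$ gives the approximate tensorisation $\Ent_\mu g\le(1+\lambda)K\sum_v\mu(\Ent_vg)$. By \cite[Fact 3.5]{CLV21}, this implies $T_{\rm mix}=O(Kn\log\log\mu_{\min}^{-1})=O(Kn\log n)$.
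\end{proof}

The log-Sobolev constant in (a) is optimal up to a factor $\log\log n$. Indeed, w.h.p.\ some component of $G$ is a star with $\Omega(\log n/\log\log n)$ leaves, and we may take $f$ to indicate that its centre is occupied. A proof of $O(n\log n)$ mixing would therefore need a different tool.

\section{Our Approach \& Contributions}\label{sec:approach}

\subsection{Entropy via Gradual Revealing}\label{sec:reveal}

Fix a set $L\subseteq V$, an integer $T\ge0$ and $\theta\in(0,1)$. Put $T'=T+\log(1/\theta)$. We reveal a random independent set $X$ using independent clocks, in two phases.
\begin{itemize}
\item During $[0,T]$, each \emph{occupied} vertex of $L$ is revealed at rate one.
\item During $(T,T'+1]$, each vertex of $L$ has its state revealed at rate one.
\end{itemize}
We write $\PP_\nu,\E_\nu$ when $X\sim\nu$. Let $U_t$ consist of the vertices that, at time $t$, are neither revealed nor adjacent to a revealed occupied vertex. Let $\mu_t$ be the posterior law of $X$ under $\PP_\mu$. It is the hard-core model on $G[U_t]$ with fugacity $\lambda e^{-\min(t,T)}$ on $L$ and $\lambda$ elsewhere, together with the revealed vertices. Let $\Sigma_t$ be the covariance matrix of $(\one_{v\in X})_{v\in L}$ under $\mu_t$.

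Finally, let $\Gamma$ consist of $V\setminus L$ and the vertices of $L$ whose second-phase clock has not rung by time $T'$. Thus $\Gamma$ is independent of $X$, it retains each vertex of $L$ independently with probability $\theta$, and $U_{T'}\subseteq\Gamma$.

\begin{lemma}\label{lem:reveal}
Suppose that all vertices of $L$ have degree at most $D_0$. Suppose also that, outside a set of values of $\Gamma$ of probability $\delta$, every possible $\mu_{T'}$ satisfies $\mathrm{LSI}(K)$. Let $\mathcal B$ be the event that $\|\Sigma_t\|>M$ for some $t\le T'+1$. Then for every probability measure $\nu=f^2\mu$,
\[
\Ent_\mu(f^2)\le C'\big(K\cE_\mu(f)+\delta\Ent_\mu(f^2)+n\,\PP_\nu(\mathcal B)\big),
\]
where $C'$ depends only on $\lambda,D_0,T,\theta,M$.
\end{lemma}

The first phase is the localisation scheme of the field dynamics \cite{CFYZ,CE}. The second is the shattering argument of \cite{CLV21}, applied only to low-degree vertices as in \cite{BGGS}. These works, like the recent criterion of Miao and Yin \cite{MY}, bound correlations under every pinning. We have such a bound only for most pinnings, which is the reason for the last term.

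\subsection{A Poincar\'e Inequality for Admissible Systems}\label{sec:adm}

We use three absolute constants, chosen in this order: $\sigma_0$ large, $\eps_0$ small, and $\lambda_0$ small. The constants $C$ do not depend on them. Fix $d>0$ and $\lambda\le\lambda_0$, and put $\eps=e^{-5\ell}$.

Call a vertex a \emph{hub} if its degree exceeds $D_0$. Let $H$ be the set of hubs and $L=V\setminus H$. Let $V_0$ be the set of vertices whose ball of radius $3$ induces a tree and contains no hub. We take $D_0=D_0(d)$ large, so that $|V\setminus V_0|\le\eps n$ by (G1). Fix an integer $T\geq1$ with $\lambda e^{-T}(d+\ell)\le\eps_0$.

For $U\subseteq V$ and $a\in[\lambda e^{-T},\lambda]$, let $\mu_{U,a}$ be the hard-core model on $G[U]$ with fugacity $a$ on $L$ and $\lambda$ on $H$. Put
\[
\sigma=\sigma(U,a)=\max\{1,\log(ad|U|/n)\},\qquad\text{so that }1\le\sigma\le\ell .
\]

\begin{definition}
The pair $(U,a)$ is \emph{admissible} if $a\ell\le\eps_0\sigma$ and, in case $\sigma>\sigma_0$, we have $U=V\setminus N[Y]$ for some independent set $Y$ of $G$.
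\end{definition}

Every pair $(U,\lambda e^{-T})$ is admissible. So is $(V,\lambda)$, because for small $\lambda_0$,
\begin{equation}\label{eq:root}
\text{either}\quad\lambda\ell\le\eps_0/e\qquad\text{or}\qquad\sigma(V,\lambda)\ge\ell/2>\sigma_0 .
\end{equation}
Indeed, if the first alternative fails, then $\ell$ is large and $\log(\lambda d)\ge\ell-2-\log(e\ell/\eps_0)$.

\begin{theorem}\label{thm:gap}
W.h.p., $\mu_{U,a}$ satisfies $\mathrm{PI}(2)$ for every admissible pair $(U,a)$.
\end{theorem}

\begin{proposition}\label{prop:adm}
W.h.p.\ the following holds for every probability measure $\nu=f^2\mu$. The $\PP_\nu$-probability that $(U_t,\lambda e^{-t})$ is inadmissible for some $t\le T$ is at most $C_*(1+\cE_\mu(f))/n$.
\end{proposition}

Theorem~\ref{thm:gap} is the main step. We start from the Bochner identity of \cite{BCDP,KKO,GJMPPS}. Its adverse term is a quadratic form of $A$ in which each free vertex has weight $\lambda$, and bounding this form by the least eigenvalue forces $\lambda=O(d^{-1/2})$. The identity also contains second derivatives of $f$, which \cite{GJMPPS} discards. We spend them to replace the weight of a vertex by its \emph{occupation ratio} given the configuration beyond its neighbours. Keeping such terms and analysing them by a Fourier expansion on stars is an idea of Chen and Liu \cite{CL}, who use it for colourings. The replacement of weights, and its combination with the signs in $A$, are what we add.

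The ratios are typically a negative power of $d$. To make use of this, we show that any measure with small Dirichlet form obeys the local Gibbs identities on average, in the spirit of locally stationary distributions \cite{LMRRW}. A union bound over the graph then shows that in \emph{every} configuration obeying these identities, the vertices with large ratio form a very small set. Small sets are sparse, and sparse subgraphs are harmless.

\section{Approximate Tensorisation of Entropy}

\subsection{Proof of Theorem \ref{thm:LSI}(a)}

Theorem~\ref{thm:gap} for $(V,\lambda)$ gives $\mathrm{PI}(2)$. For the second claim we apply Lemma~\ref{lem:reveal} with $M=2$. For an admissible pair, $\mathrm{PI}(2)$ applied to linear functions gives $\|\Sigma_t\|\le2$. All pairs that occur after time $T$ are admissible. So Proposition~\ref{prop:adm} gives $n\PP_\nu(\mathcal B)\le C_*(1+\cE_\mu(f))$.

Let $k=\lceil\log n\rceil$. The expected number of $k$-vertex subtrees of $G$ is at most
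\begin{equation}\label{eq:trees}
\tbinom nk k^{k-2}(d/n)^{k-1}\le ne^{\ell k}.
\end{equation}
Condition on such a tree being present. If half of its vertices are hubs, then at least $(D_0/4-1)k$ further edges meet it. For large $D_0$ this has probability at most $e^{-(D_0/4-1)k}$. Otherwise the tree lies in $\Gamma$ with probability at most $\theta^{k/2}$. Take $D_0$ large and $\theta$ small in terms of $d$. By Markov's inequality, w.h.p.\ $G$ is such that, with probability $1-o(1)$ over $\Gamma$, all components of $G[\Gamma]$ have fewer than $k$ vertices.

In that case $\mu_{T'}$ is a product of admissible systems on fewer than $k$ vertices each. By Theorem~\ref{thm:gap} and \eqref{eq:DS}, it satisfies $\mathrm{LSI}(C_*\log n)$. Lemma~\ref{lem:reveal} with $\delta=o(1)$ and homogeneity now give
\[
\Ent_\mu(f^2)\le C_*\big(\log n\cdot\cE_\mu(f)+\mu(f^2)\big)\qquad\text{for all }f.
\]
Apply this to $f-\mu(f)$, and use \eqref{eq:Rot} and $\mathrm{PI}(2)$. \qed

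\subsection{Proof of Lemma \ref{lem:reveal}}

The posterior under $\PP_\nu$ is $\nu_t=f^2\mu_t/\mu_t(f^2)$. Let $p,p'\in[0,1]^L$ be the vectors of occupation probabilities under $\mu_t$ and $\nu_t$, and put $I_t=\|p'-p\|_2^2$. The two vectors agree outside $U_t$. For $v\in L\cap U_t$ we have $p_v\in[b,1-b]$, where $b=\min(1,\lambda) e^{-T}(1+\lambda)^{-D_0-1}$. Let
\[
\mathcal H(t)=\E_\nu\,\mathrm{KL}(\nu_t\|\mu_t)=\E_\mu\Ent_{\mu_t}(f^2).
\]
By the chain rule, $\mathcal H(0)-\mathcal H(t)$ is the relative entropy between the laws of the observations up to time $t$. Put $\phi(x,y)=x\log(x/y)-x+y$. Comparing the intensities of the observations gives $-\mathcal H'(t)=\E_\nu\sum_v\phi(p'_v,p_v)$ in the first phase. In the second phase, $\phi(1-p'_v,1-p_v)$ is added to each term. In both phases,
\begin{equation}\label{eq:HI}
\tfrac12\E_\nu I_t\le-\mathcal H'(t)\le\tfrac2b\E_\nu I_t .
\end{equation}

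Under $\PP_\nu$ the vector $p'$ is a martingale. The vector $p$ is a martingale under $\PP_\mu$. When $w$ is revealed to be occupied, $p$ jumps by $\Sigma_t(\cdot,w)/p_w$. When $w$ is revealed to be unoccupied, it jumps by $-\Sigma_t(\cdot,w)/(1-p_w)$. Hence the drift of $p$ under $\PP_\nu$ is $\Sigma_t\Lambda_t(p'-p)$, where $\Lambda_t$ is diagonal with entries in $[0,b^{-2}]$. By convexity, the drift of $I_t$ is at least $-2b^{-2}\|\Sigma_t\|I_t$.

Let $t_*=\inf\{t:\|\Sigma_t\|>M\}$. Then $e^{2Mt/b^2}I_{t\wedge t_*}$ is a submartingale. Since $0\le I_t\le n$, we get
\[
\E_\nu I_t\le C'\big(\E_\nu I_{t'}+n\PP_\nu(\mathcal B)\big)\qquad\text{for }t\le t'\le T'+1.
\]
Integrate over $t\in[0,T']$ and $t'\in[T',T'+1]$. By \eqref{eq:HI}, $\mathcal H(0)\le C'(\mathcal H(T')+n\PP_\nu(\mathcal B))$.

It remains to bound $\mathcal H(T')$. The second formula in \eqref{eq:dir} shows that
\begin{equation}\label{eq:avgdir}
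\E_\mu\cE_{\mu_t}(f)\le\cE_\mu(f)\qquad\text{for all }t.
\end{equation}
So the good values of $\Gamma$ contribute at most $K\cE_\mu(f)$. Since $\Gamma$ is independent of $X$, we have $\E_\mu[\Ent_{\mu_{T'}}(f^2)\mid\Gamma]\le\Ent_\mu(f^2)$. So the other values contribute at most $\delta\Ent_\mu(f^2)$. \qed

\section{Proof of Theorem \ref{thm:gap} -- The Poincar\'e Inequality}\label{sec:gap}

In Sections \ref{sec:gap}--\ref{sec:typ} we assume (G1)--(G6) and that $n$ is large. We write $\pi=\mu_{U,a}$ and $\cE=\cE_\pi$, and we denote the fugacities by $\lambda_v\le\lambda$. Neighbourhoods are taken in $G[U]$. The generator associated with $\cE$ is
\[
\cL f=\sum_{v\in\eta}\big(f(\eta-v)-f(\eta)\big)+\sum_{v\in F}\lambda_v\nabla_vf .
\]
Fix $f$. For $u\in U$, let $Z_u$ be the partition function of the subgraph induced by those neighbours of $u$ that have no neighbour in $\eta\setminus N[u]$. Put
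\[
s_u=\log Z_u,\qquad R_u=\lambda_u/Z_u,\qquad g_u=\nabla_uf(\eta\setminus N[u]),\qquad x_u=R_ug_u .
\]
All of these depend only on $\eta\setminus N[u]$. Given $\eta\setminus N[u]$, the vertex $u$ is free with probability $1/(Z_u+\lambda_u)$. Hence, for every $\psi\ge0$ that depends only on $\eta\setminus N[u]$,
\begin{equation}\label{eq:Rpsi}
\pi(R_u\psi)\le2\lambda_u\pi(\one_{u\in F}\psi).
\end{equation}
Define
\begin{gather*}
\cD_u=\lambda_u\sum_{v\notin N[u]}\lambda_v\pi\big(\one_{u,v\in F}(\nabla_vg_u)^2\big),\qquad\cQ=\cE(f)+\sum_u\cD_u,\\
\cN(\eta)=\sum_u\frac{x_u^2}{R_u}\Big(1+\frac{(AR)_u}{1+s_u}\Big).
\end{gather*}

\begin{proposition}\label{prop:bochner}
We have $\pi((\cL f)^2)\ge(1-C\sqrt\lambda)\cQ+\pi(x\tr Ax)$ and $\pi(\cN)\le C\cQ$.
\end{proposition}

In Section~\ref{sec:typ} we define a function $\Xi(\eta)$ that measures how far $\eta$ is from satisfying four local Gibbs identities. Changing the state of one vertex changes $\Xi$ by at most $C_*$. We call $\eta$ \emph{typical} for $(U,a)$ if $\Xi(\eta)\le\eps n$. Let $\gamma=10^{-5}$.

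\begin{lemma}\label{lem:LLN}
For every pair $(U,a)$ and every function $\varphi$,
\[
\pi\big(\varphi^2\one_{\Xi\ge\eps n/2}\big)\le\frac{C_*}n\big(\pi(\varphi^2)+\cE(\varphi)\big).
\]
\end{lemma}

\begin{proposition}\label{prop:structure}
Let $(U,a)$ be admissible with $\sigma>\sigma_0$, and let $\eta$ be typical. Then $\frac dn\sum_{v\in U\cap V_0}R_v\le15\sigma$. Moreover, all but $\frac nd\ell e^{-\gamma\sigma/2}$ vertices $v\in U$ lie in $V_0$ and satisfy $3\gamma\sigma\le s_v\le e^{\gamma\sigma}$.
\end{proposition}

We need two ways of comparing $x\tr Ax$ with $\cN$. Both hold for every $\eta$.

\begin{lemma}\label{lem:forms}
\textup{(a)} Suppose that a set $E'$ of edges has an orientation with out-degrees at most $D$, and that all its endpoints have fugacity at most $a'$. Then $\sum_{uh\in E'}|x_ux_h|\le\sqrt{a'D}\,\cN$.

\textup{(b)} Suppose that $R_u\le\bar R$ and $s_u\le\bar s$ for all $u\in S\subseteq U$, and put $\rho=\frac dn\sum_{u\in S}R_u$. Then the restriction $x_S$ of $x$ to $S$ satisfies, for every $\tau\ge1$,
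\[
x_S\tr Ax_S\ge-C\Big(\bar R\tau\ell+\frac{1+\bar s+\rho}\tau\Big)\cN .
\]
\end{lemma}

\begin{proof}
(a) For an edge directed from $u$ to $h$, use $2|x_ux_h|\le\alpha x_u^2/R_u+R_ux_h^2/\alpha$. The first terms sum to at most $\alpha D\cN$. Since $R_h(1+s_h)=\lambda_he^{-s_h}(1+s_h)\le a'$, the second terms sum to at most $a'\cN/\alpha$. Take $\alpha=\sqrt{a'/D}$.

(b) Put each $u\in S$ into a random set $S'$ independently with probability $R_u/\bar R$, and let $y_u=\one_{u\in S'}\bar Rx_u/R_u$. Then $\E\,y\tr Ay=x_S\tr Ax_S$ and $\E y_u^2=\bar Rx_u^2/R_u$. Given $u\in S'$, the mean of $\deg_{S'}(u)+d|S'|/n$ is at most $((AR)_u+\rho)/\bar R+d/n$. Apply (G6) to $y$ and $S'$, and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\delta>0$ be a small absolute constant. We claim that $\sigma_0,\eps_0,\lambda_0$ can be chosen so that
\begin{equation}\label{eq:typform}
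x\tr Ax\ge-\delta\cN\qquad\text{for every typical }\eta .
\end{equation}
Since $|H|\le\eps n\le\frac nd\ell e^{-\ell}$, (G4) orients the edges meeting $H$ with out-degrees at most $C$. By Lemma~\ref{lem:forms}(a), they contribute at least $-C\sqrt\lambda\,\cN$. For the other edges we choose a set $B$ with $U\setminus V_0\subseteq B\subseteq U$. We apply Lemma~\ref{lem:forms}(a) with $a'=a$ to those that meet $B$, and Lemma~\ref{lem:forms}(b) to $S=U\setminus B$.

Suppose first that $\sigma>\sigma_0$, and let $B$ be the exceptional set of Proposition~\ref{prop:structure}. By (G4) we may take $D=C\ell/\sigma$, so $aD\le C\eps_0$. On $S$ we take $\bar R=ae^{-3\gamma\sigma}$, $\bar s=e^{\gamma\sigma}$ and $\tau=e^{2\gamma\sigma}$. The total coefficient of $-\cN$ is at most
\[
C\big(\sqrt\lambda+\sqrt{\eps_0}+\sigma e^{-\gamma\sigma}\big).
\]

Now suppose that $\sigma\le\sigma_0$. Let $\bar s=Ce^{\sigma_0}$, and let $B$ consist of $U\setminus V_0$ and the vertices of $U$ with $\deg_U(v)>\bar s/a$. By (G3), $|B|\le2\frac nd\ell$. So (G4) gives $D\le C\ell$, and $aD\le C\eps_0\sigma_0$. On $S$ we have $s_v\le a\deg_U(v)\le\bar s$ and $\rho\le e^{\sigma_0}$. We take $\bar R=a$ and $\tau=\eps_0^{-1/2}$. The total coefficient is at most $C(\sqrt\lambda+e^{\sigma_0}\sqrt{\eps_0})$. This proves \eqref{eq:typform}.

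For atypical $\eta$ we use $|x\tr Ax|\le\log n\sum_uR_ug_u^2$, which follows from (G1). Such an $\eta$ has $\Xi(\eta\setminus N[u])\ge\eps n/2$ for every $u$. Put $\varphi_u=\sqrt{\lambda_u}\one_{u\in F}g_u$. Adding a vertex outside $N[u]$ does not affect whether $u$ is free, so $\cE(\varphi_u)\le\cD_u+(1+\log n)\pi(\varphi_u^2)$. Also $\sum_u\pi(\varphi_u^2)=\cE(f)$. By \eqref{eq:Rpsi} and Lemma~\ref{lem:LLN},
\[
\pi\big(\one_{\Xi>\eps n}|x\tr Ax|\big)\le2\log n\sum_u\pi\big(\varphi_u^2\one_{\Xi\ge\eps n/2}\big)\le\frac{C_*\log^2n}n\,\cQ .
\]
Proposition~\ref{prop:bochner} now gives $\pi((\cL f)^2)\ge(1-C\sqrt\lambda-C\delta-o(1))\cQ\ge\frac12\cE(f)$. Taking $f$ to be an eigenfunction shows that every non-zero eigenvalue of $-\cL$ is at least $\frac12$. The chain is irreducible, so $\mathrm{PI}(2)$ holds.
\end{proof}

\section{A Bochner Inequality with Occupation Ratios -- Proof of Proposition \ref{prop:bochner}}

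We first bound how far a function can be from its mean at the empty set.

\begin{lemma}\label{lem:hardy}
Consider a hard-core model on a disjoint union of vertices and edges, with fugacities at most $1$. Let $t$ be the sum of the fugacities, $Z$ the partition function and $\cE'$ the Dirichlet form. Then $\log Z\ge t/2$, and every $g$ with mean $\bar g$ satisfies
\[
\Var g\le\cE'(g),\qquad\frac{(g(\emptyset)-\bar g)^2}Z\le\frac C{1+t}\,\cE'(g).
\]
\end{lemma}

\begin{proof}
Let $\Lambda_j\le2$ be the total fugacity of component $j$. Then $Z=\prod_j(1+\Lambda_j)\ge e^{t/2}$. On a single component the Dirichlet form equals the mean of $(g-g(\emptyset))^2$, so it dominates the variance. Hence the orthogonal Efron--Stein decomposition $g=\sum_Sg_S$, over sets $S$ of components, satisfies $\cE'(g)\ge\sum_S|S|\,\|g_S\|^2\ge\Var g$.

On the mean-zero functions of component $j$, evaluation at $\emptyset$ has squared norm $\Lambda_j$. So $g_S(\emptyset)^2\le\|g_S\|^2\prod_{j\in S}\Lambda_j$. By Cauchy--Schwarz, $(g(\emptyset)-\bar g)^2$ is at most $\cE'(g)$ times
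\[
\sum_{S\ne\emptyset}\frac{\prod_{j\in S}\Lambda_j}{|S|}\le2\int_0^1\prod_j(1+z\Lambda_j)\,dz\le2Z\int_0^1e^{-(1-z)t/3}\,dz\le\frac{CZ}{1+t}.\qedhere
\]
\end{proof}

\subsection{The Bochner Identity}
Let $y_u=\lambda_u\one_{u\in F}g_u$, and let $\cL_u$ be the generator on $G[U\setminus N[u]]$. For $u\in F$, subtracting $\cL f(\eta)$ from $\cL f(\eta+u)$ gives
\[
\nabla_u\cL f=\cL_ug_u-g_u-\sum_{v\in N[u]}y_v .
\]
Integration by parts gives $\pi((\cL f)^2)=-\sum_u\pi(y_u\nabla_u\cL f)$. Conditioned on $u\in F$, the measure $\pi$ is the hard-core model on $G[U\setminus N[u]]$, so $-\pi(y_u\cL_ug_u)=\cD_u$. Therefore
\begin{equation}\label{eq:bochner}
\pi((\cL f)^2)=\cQ+\pi(y\tr y)+\pi(y\tr Ay).
\end{equation}

\subsection{Replacing $y$ by $x$}
Call an edge \emph{plain} if it lies on no cycle of length at most $4$. By (G1), each vertex meets at most two edges that are not plain. By \eqref{eq:Rpsi}, these edges contribute at most $C\lambda\cE(f)$ in absolute value to $\pi(y\tr Ay)$ and to $\pi(x\tr Ax)$.

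Fix a plain edge $uh$ and condition on $\omega=\eta\setminus(N[u]\cup N[h])$. Let $\alpha$ and $\beta$ be the restrictions of $\eta$ to $N(u)\setminus\{h\}$ and $N(h)\setminus\{u\}$. These two sets are disjoint and non-adjacent, and each spans at most one edge. On the vertices of each set that have no neighbour in $\omega$, consider the hard-core model. Denote the partition functions by $Z_\alpha,Z_\beta$, the total fugacities by $t_\alpha,t_\beta$, and the Dirichlet forms by $\cE_\alpha,\cE_\beta$.

Given $\omega$, the function $g_u$ depends only on $\beta$, and $g_h$ only on $\alpha$. Let $\bar g_u,\bar g_h$ be their means in these two models, and put $r_{uh}=g_u(\emptyset)-\bar g_u$ and $r_{hu}=g_h(\emptyset)-\bar g_h$.

Summing over the states of $u$ and $h$ multiplies the weight of $(\alpha,\beta)$ by $1+\lambda_u\one_{\alpha=\emptyset}+\lambda_h\one_{\beta=\emptyset}$. Moreover,
\begin{equation}\label{eq:Zu}
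Z_u=Z_\alpha(1+\lambda_h\one_{\beta=\emptyset}),\qquad Z_h=Z_\beta(1+\lambda_u\one_{\alpha=\emptyset}).
\end{equation}
With $c_{uh}=\lambda_u\lambda_h/((1+\lambda_u)(1+\lambda_h))$ we have
\[
\frac{1+\lambda_u\one_{\alpha=\emptyset}+\lambda_h\one_{\beta=\emptyset}}{(1+\lambda_u\one_{\alpha=\emptyset})(1+\lambda_h\one_{\beta=\emptyset})}=1-c_{uh}\one_{\alpha=\beta=\emptyset}.
\]
It follows that
\begin{align*}
\pi(x_ux_h\mid\omega)&=\lambda_u\lambda_h\pi(u,h\in F\mid\omega)\Big(\bar g_u\bar g_h-\frac{c_{uh}\,g_u(\emptyset)g_h(\emptyset)}{Z_\alpha Z_\beta}\Big),\\
\pi(y_uy_h\mid\omega)&=\lambda_u\lambda_h\pi(u,h\in F\mid\omega)\,g_u(\emptyset)g_h(\emptyset).
\end{align*}
Subtracting and averaging over $\omega$,
\begin{equation}\label{eq:diff}
\pi(y_uy_h-x_ux_h)=\lambda_u\lambda_h\,\pi\Big(\one_{u,h\in F}\Big[r_{uh}g_h+r_{hu}g_u-r_{uh}r_{hu}+\frac{c_{uh}g_ug_h}{Z_\alpha Z_\beta}\Big]\Big).
\end{equation}

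Let $t_v=\sum_{w\in N(v)\cap F}\lambda_w$. When $u,h\in F$, we have $t_h=t_\beta+\lambda_u$, and so $Z_\beta\ge1+t_\beta\ge(1+t_h)/2$. The same holds with $u$ and $\alpha$ in place of $h$ and $\beta$.

Given $\omega$ and $u\in F$, the configuration $\beta$ follows its hard-core law, and $h$ is free exactly when $\beta=\emptyset$. Thus $\cD_{uh}:=\lambda_u\pi(\one_{u\in F}\cE_\beta(g_u))$ is the part of $\cD_u$ with $v\in N(h)\setminus\{u\}$. For fixed $u$ these sets are disjoint as $uh$ ranges over the plain edges, so $\sum_h\cD_{uh}\le\cD_u$. Summing over ordered plain pairs, Lemma~\ref{lem:hardy} and the definition of $t_h$ give, respectively,
\begin{align*}
\Sigma_1&:=\sum_{(u,h)}\lambda_u\lambda_h\pi\big(\one_{u,h\in F}(1+t_h)r_{uh}^2\big)\le C\lambda\sum_{(u,h)}\cD_{uh}\le C\lambda\cQ,\\
\Sigma_2&:=\sum_{(u,h)}\lambda_u\lambda_h\pi\Big(\one_{u,h\in F}\frac{g_h^2}{1+t_h}\Big)\le\cE(f)\le\cQ .
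\end{align*}
By Cauchy--Schwarz, the sum of \eqref{eq:diff} over the plain edges is at most $C(\sqrt{\Sigma_1\Sigma_2}+\Sigma_1+\lambda^2\Sigma_2)\le C\sqrt\lambda\,\cQ$ in absolute value. With \eqref{eq:bochner}, this proves the first claim.

\subsection{The Bound on $\pi(\cN)$}
Note that $x_u^2/R_u=R_ug_u^2$. By \eqref{eq:Rpsi}, the sum $\sum_u\pi(R_ug_u^2)$ is at most $2\cE(f)$. This also bounds the contribution to $\pi(\cN)$ of the edges that are not plain, up to a constant factor.

For a plain edge, \eqref{eq:Zu} gives $R_h\le\lambda_h/Z_\beta$ and $s_u\ge t_\alpha/2$. The mean of $g_u^2$ over $\beta$ is at most $\cE_\beta(g_u)+2r_{uh}^2+2g_u(\emptyset)^2$. Hence, by \eqref{eq:Rpsi} and Lemma~\ref{lem:hardy},
\[
\pi\Big(\frac{R_ug_u^2R_h}{1+s_u}\Big)\le C\lambda_u\lambda_h\pi\Big(\frac{\one_{u\in F}\,g_u^2}{Z_\beta(1+t_\alpha)}\Big)\le C\lambda\cD_{uh}+C\lambda_u\lambda_h\pi\Big(\one_{u,h\in F}\frac{g_u^2}{1+t_u}\Big).
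\]
The sum of these terms is at most $C(\lambda\cQ+\Sigma_2)\le C\cQ$. \qed

\section{Typical Configurations}\label{sec:typ}

Let $q=1/(1+a)$, so that $e^{-a}\le q\le e^{-4a/5}$. Let $W=\eta\cup F$ be the set of vertices of $U$ with no occupied neighbour, and put
\[
\kappa=\frac dn|F|,\qquad P_v=\sum_{w\in N(v)\setminus\eta}q^{\deg_W(w)} .
\]
For $v\in U\cap V_0$ we have $Z_v=q^{-k_v}$, where $k_v$ counts the neighbours of $v$ with no neighbour in $\eta\setminus N[v]$. If $v\notin\eta$, then $k_v=\deg_W(v)$. For $v\in U\cap V_0$ define
\begin{align*}
\zeta^1_v&=\one_{v\in\eta}-a\one_{v\in F},&\zeta_v^2&=\one_{v\in F}-\one_{v\notin\eta}\,q^{\deg_W(v)},\\
\zeta^3_v&=\one\{P_v\ge24\ell,\ k_v\le P_v/2\},&\zeta^4_v&=\one\{v\in\eta,\ s_v>e^{\gamma\sigma}\}.
\end{align*}
Let $\pi^v$ denote conditional expectation given the configuration at distance more than $2$ from $v$ in $G$, and set
\[
\Xi=\max_{1\le i\le4}\Big|\sum_{v\in U\cap V_0}(\zeta_v^i-\pi^v\zeta_v^i)\Big| .
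\]
Each summand is bounded, and depends only on the ball of radius $3$ around $v$. Every vertex lies in at most $C_*$ of these balls. So one vertex changes each sum by at most $C_*$.

Conditioning on $\eta\setminus N[v]$ shows that $\pi^v\zeta^1_v=\pi^v\zeta^2_v=0$ and $\pi^v\zeta^4_v\le a\exp(-e^{\gamma\sigma})$. We claim that $\pi^v\zeta_v^3\le e^{-3\ell}$. Condition also on the state of $v$. For $w\in N(v)$, let $k'_w$ count the neighbours of $w$ other than $v$ that have no occupied neighbour at distance $3$ from $v$. The branches at $v$ are independent, and $w$ is counted in $k_v$ with probability $q^{k'_w}$ if $v\in\eta$, and $(1+a)/(q^{-k'_w}+a)\ge q^{k'_w}$ otherwise. If $w\notin\eta$, then $k'_w\le\deg_W(w)$. Thus $\bar P=\sum_wq^{k'_w}$ is determined by the conditioning and is at least $P_v$. Chernoff's bound gives probability at most $e^{-\bar P/8}$ for $k_v\le\bar P/2$, which proves the claim.

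Since $|V\setminus V_0|\le\eps n$, every typical $\eta$ therefore has the following properties.
\begin{enumerate}
\item[(T1)] $|\eta|\le a|F|+2\eps n$.
\item[(T2)] $\big||F|-\sum_{w\in U\setminus\eta}q^{\deg_W(w)}\big|\le2\eps n$.
\item[(T3)] All but $(e^{-3\ell}+2\eps)n$ vertices $v\in U$ lie in $V_0$ and have $\zeta^3_v=0$.
\item[(T4)] At most $\frac nd\exp(\sigma-e^{\gamma\sigma})+2\eps n$ occupied vertices have $s_v>e^{\gamma\sigma}$.
\end{enumerate}

\subsection{Proof of Lemma \ref{lem:LLN}}
Let $S=\sum_v\xi_v$ be one of the four sums in $\Xi$, or its negative, so that $\pi^v\xi_v=0$. Put $\chi=\min\{1,(4S/(\eps n)-1)_+\}$ and $\psi=\chi\varphi$. Let $m_v=\pi^v\psi$. Then
\[
\frac{\eps n}4\pi(\psi^2)\le\pi(\psi^2S)=\sum_v\pi\big((\psi^2-m_v^2)\xi_v\big)\le C\pi(\psi^2)^{1/2}\sum_v\pi\big((\psi-m_v)^2\big)^{1/2}.
\]
The balls of radius $2$ around vertices of $V_0$ have bounded size, and the fugacities lie in a fixed compact interval of positive numbers. So each ball satisfies $\mathrm{PI}(C_*)$ under any boundary condition. The balls have bounded overlap, so $\sum_v\pi((\psi-m_v)^2)\le C_*\cE(\psi)$. By Cauchy--Schwarz, $\pi(\psi^2)\le C_*\cE(\psi)/n$.

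Finally, $|\nabla_v\chi|\le C_*/n$ gives $\cE(\psi)\le2\cE(\varphi)+C_*\pi(\varphi^2)/n$. Since $\chi=1$ when $S\ge\eps n/2$, summing over the eight choices of $S$ proves the lemma. \qed

\subsection{The Number of Free Vertices}
Part (a) of the next lemma follows the usual lower bound on the occupancy of triangle-free graphs \cite{DJPR}.

\begin{lemma}\label{lem:free}
There is an absolute constant $C_1$ such that the following holds for every pair $(U,a)$ and every typical $\eta$.
\begin{enumerate}
\item[(a)] If $\sigma>\sigma_0$ and $a\ell\le\eps_0\sigma$, then $a\kappa\ge\sigma/100$.
\item[(b)] If $\kappa\ge C_1\ell$, then $J=\{w\in U:\deg_W(w)<\kappa/4\}$ has size at most $|F|/10$, and $a\kappa\le5\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (T1), $d|W|/n\le2\kappa+1$. By (G2), at least half of the vertices of $U$ have $\deg_W(w)\le32\kappa+C\ell$. By (T1) and (T2),
\[
2|F|+4\eps n\ge\sum_{w\in U}q^{\deg_W(w)}\ge\tfrac12|U|e^{-a(32\kappa+C\ell)} .
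\]
Multiplying by $ad/n$ gives $2a\kappa+1\ge\frac12\exp(\sigma-32a\kappa-C\eps_0\sigma)$. For large $\sigma$ and small $\eps_0$, this rules out $a\kappa<\sigma/100$.

(b) A subset $J'\subseteq J$ of size $\lceil|F|/10\rceil$ would satisfy $\kappa|J'|/4>e(J',F)\ge\kappa|J'|/2-C\ell|F|$, by (G2). This is impossible for large $C_1$. Also $2\eps n\le|F|/10$. So (T2) gives $|F|\le2|U|q^{\kappa/4}$, and hence $a\kappa\le2e^{\sigma-a\kappa/5}$. Since $\sigma\ge1$, it follows that $a\kappa\le5\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:structure}}
By Lemma~\ref{lem:free}(a), $\kappa\ge\ell/(100\eps_0)$, so Lemma~\ref{lem:free}(b) applies. Thus
\[
\sigma/100\le a\kappa\le5\sigma,\qquad q^{\kappa/4}\le e^{-\sigma/500},\qquad|W|\le2|F| .
\]
By (T1) and (T2), $\sum_{v\in U\cap V_0}R_v\le a|\eta|+a\sum_{v\in U\setminus\eta}q^{\deg_W(v)}\le3a|F|$. This is the first claim.

\emph{Vertices with large $s_v$.} If $v\in V_0$ is unoccupied and $s_v>e^{\gamma\sigma}$, then $\deg_W(v)>e^{\gamma\sigma}/a\ge\kappa e^{\gamma\sigma}/(5\sigma)$. By (G3), there are at most $C\frac nd\ell\sigma e^{-\gamma\sigma}$ such vertices. The occupied ones are covered by (T4).

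\emph{Vertices with small $s_v$.} Let $b=\lceil\frac nd\ell e^{-\sigma/1000}\rceil$. We claim that fewer than $b$ vertices of $U$ have $P_v<\kappa/20$. Suppose that $B$ is a set of $b$ such vertices. Put $W'=W\setminus B$ and $U'=U\setminus(W\cup B)$, and for $w\in U'$ let
\[
\psi_w=\min\{q^{\deg_{W'}(w)},q^{\kappa/4}\}.
\]
The sum in (T2) is at least $0.9|F|$. The set $J$ contributes at most $0.1|F|$ to it. The set $(F\cup B)\setminus J$ contributes at most $2|F|e^{-\sigma/500}\le0.1|F|$. Every other term is at most the corresponding $\psi_w$. Hence $\sum_{w\in U'}\psi_w\ge|F|/2$.

By admissibility, $U=V\setminus N[Y]$ for an independent set $Y$. By (G2), $|Y|\le C\ell n/d\le|F|$. So (G5) applies to $Y,W',B$ with $m=2|F|$, and its sets are $J_k=\{w\in U':\deg_{W'}(w)\le k\}$. The function $\psi$ is a non-negative combination of the indicators of the $J_k$, with coefficients summing to at most $e^{-\sigma/500}$. Therefore
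\begin{equation}\label{eq:fresh}
\sum_{w\in U'}\psi_w\deg_B(w)\ge\frac{b\kappa}4-C\kappa\frac nd\ell e^{-\sigma/500}\ge\frac{b\kappa}5 .
\end{equation}

By (G4), the edges meeting $B$ have an orientation with out-degrees at most $D=C\ell/\sigma$. For small $\eps_0$ we have $q^{2D}\ge\frac12$ and $2D\le\kappa/20$. If $w\in U'$ has $\deg_B(w)>2D$, then at least half of its edges to $B$ are directed towards $w$. So such vertices contribute at most $2Db$ to \eqref{eq:fresh}. Every other $w\in U'$ has $q^{\deg_W(w)}\ge\psi_w/2$. Consequently
\[
\sum_{v\in B}P_v\ge\sum_{w\in U'}q^{\deg_W(w)}\deg_B(w)\ge\frac12\Big(\frac{b\kappa}5-\frac{b\kappa}{20}\Big)>\frac{b\kappa}{20},
\]
a contradiction. This proves the claim.

Since $\kappa/20\ge24\ell$, (T3) shows that all but $b+(e^{-3\ell}+2\eps)n$ vertices of $U$ lie in $V_0$ and have $k_v\ge\kappa/40$. For these, $s_v\ge a\kappa/50\ge3\gamma\sigma$. As $\sigma_0<\sigma\le\ell$, the exceptional sets together have size at most $\frac nd\ell e^{-\gamma\sigma/2}$. \qed

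\subsection{Proof of Proposition \ref{prop:adm}}
For $j=0,\dots,T$, write $a_j=\lambda e^{-j}$ and $\sigma^{(j)}=\sigma(U_j,a_j)$. By Lemma~\ref{lem:LLN} and \eqref{eq:avgdir}, the $\PP_\nu$-probability that $X\cap U_j$ is atypical for $(U_j,a_j)$ equals
\[
\E_\mu\,\mu_j\big(f^2\one_{\Xi>\eps n}\big)\le\frac{C_*}n\big(1+\cE_\mu(f)\big).
\]
So it suffices to treat the case in which all $T+1$ configurations are typical. We claim that then $a_j\ell\le\eps_0\sigma^{(j)}/e$ for every $j$.

This is clear under the first alternative of \eqref{eq:root}. Under the second, Lemma~\ref{lem:free}(a) for $(V,\lambda)$ gives $\kappa\ge\ell/(200\lambda)\ge C_1\ell$. The free set of $X\cap U_j$ in $G[U_j]$ equals the free set of $X$ in $G$, so $\kappa$ is the same for all $j$. Lemma~\ref{lem:free}(b) for $(U_j,a_j)$ now gives $a_j\ell\le1000\lambda\sigma^{(j)}$, and the claim follows for small $\lambda_0$.

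For $t\in[j-1,j]$ we have $U_t\supseteq U_j$ and $a_j\le\lambda e^{-t}\le ea_j$. Hence $\lambda e^{-t}\ell\le\eps_0\sigma(U_t,\lambda e^{-t})$. Also $U_t=V\setminus N[Y]$, where $Y$ is the set revealed by time $t$. So the pair is admissible. \qed

\section{The Uniqueness Region -- Proof of Theorem \ref{thm:LSI}(b)}

Fix $d<d_1<d_2<d_3$ with $\lambda<\lambda_c(d_3)$. Let $N_{v,i}$ be the number of paths with $i$ edges that start at $v$, and let $S_v=\sum_iN_{v,i}d_2^{-i}$ be the $d_2$-branching value of \cite{BGGS}. We apply Lemma~\ref{lem:reveal} with $T=0$ and $L=\{v:S_v\le K_0\}$, for a large constant $K_0$. Vertices of $L$ have degree at most $d_2K_0$.

Write $\mathcal I(v,u)$ for the absolute change in the occupation probability of $u$ when $v$ is switched from unoccupied to occupied. We use \cite[Proposition 7.3]{EF} in the following form. If $\lambda<\lambda_c(d_3)$, and a tree with some leaves pinned has $d_3$-branching value at most $\alpha$ at its root $v$, then $\sum_{u\ne v}\mathcal I(v,u)\le C_*(\alpha\deg v)^{1/\chi}$, where $\chi=\chi(d_3)\in(1,2)$.

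By \cite[Lemma 8]{CLV20}, the total influence of $v$ in a graph is at most its total influence in the tree of self-avoiding walks from $v$. For any induced subgraph of $G$, this tree has at most $N_{v,i}+iN_{v,i-1}$ vertices at depth $i$, so $\alpha\le C_*S_v$. Since $|\Sigma_t(v,u)|\le\mathcal I(v,u)$ for $u\ne v$, the absolute row sums of $\Sigma_t$ are bounded by a constant $M$. Thus $\mathcal B$ is empty.

\begin{lemma}\label{lem:shatter}
For $K_0$ large and $\theta$ small, w.h.p.\ over $G$ and $\Gamma$, every component of $G[\Gamma]$ has at most $(\log n)^{C_*}$ vertices and at most one cycle.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:LSI}(b)]
Let $K(G')$ be the best Poincar\'e constant of the hard-core model $\pi$ on a graph $G'$. For a vertex $v$ and $c=\pi(f\mid v\notin\eta)$,
\[
\Var_\pi f\le\pi\big((f-c)^2\big)\le2\pi\big(\one_{v\in\eta}(f(\eta)-f(\eta-v))^2\big)+(1+2\lambda)\pi\big(\one_{v\notin\eta}(f-c)^2\big).
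\]
So $K(G')\le\max\{2,(1+2\lambda)K(G'-v)\}$. If $G'$ has $k$ vertices and at most one cycle, delete a vertex of the cycle and then repeatedly delete the centroid of each tree. This gives $K(G')\le2(1+2\lambda)^{2+\log_2k}$.

By Lemma~\ref{lem:shatter}, Markov's inequality and \eqref{eq:DS}, w.h.p.\ the hypothesis of Lemma~\ref{lem:reveal} holds with $K=(\log n)^{C_*}$ and $\delta=o(1)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shatter}]
We use three properties that hold w.h.p. First, for a small $c=c(d)>0$, every ball of radius $14c\log n$ contains at most one cycle. This is the standard first moment bound for two short cycles joined by a short path.

Second, $N_{v,i}\le d_1^i\log n$ for all $v$ and $i$, by \cite[Lemma 9]{BGGS}. So for $r=\lceil C_*\log\log n\rceil$, the terms with $i>r$ contribute at most $1$ to each $S_v$. Also, balls of radius $6r$ have size $(\log n)^{O(1)}$.

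Third, let $m=\lfloor c\log n/r\rfloor$ and $k=14rm$. Then every connected set $Q$ with $|Q|\le k$ satisfies
\begin{equation}\label{eq:growth}
\sum_wd_1^{-\dist(w,Q)}\le C_*k .
\end{equation}
To see this, condition on a spanning tree of $Q$ being present. The breadth-first search from $Q$ is dominated by $k$ independent branching processes with offspring law $\mathrm{Bin}(n,d/n)$. For one process with generation sizes $Z_i$, let $M_j(s)=\log\E\exp(s\sum_{i\le j}d_1^{-i}Z_i)$. Then $M_{j+1}(s)\le s+d(e^{M_j(s/d_1)}-1)$. Since $d<d_1$, induction gives $M_j(s)\le C_*s$ for all $j$ and all small $s$. Chernoff's bound and \eqref{eq:trees} now prove \eqref{eq:growth}.

Let $\mathcal C$ be a component of $G[\Gamma]$. Take a maximal set $\mathcal M\subseteq\mathcal C$ of vertices at pairwise distance more than $6r$ in $G$. Joining two of them whenever their distance is at most $13r$ makes $\mathcal M$ connected. If $|\mathcal M|<m$, then $\mathcal C$ has polylogarithmic size and lies in a ball of radius $14c\log n$, as required.

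Suppose that $|\mathcal M|\ge m$, and choose $m$ of its vertices that are connected in the above sense. From each of them start a path inside $\mathcal C$ with $r$ vertices. These paths lie in a connected set $Q$ with $|Q|\le k$, and their $r$-neighbourhoods are disjoint. By the first two properties,
\[
S_v\le1+2\sum_{w:\,\dist(v,w)\le r}d_2^{-\dist(v,w)} .
\]
If $w$ is within distance $r$ of one of the paths, then that path splits into at most two paths of the breadth-first tree of $w$. So it has at most four vertices at any given distance from $w$. By \eqref{eq:growth}, the sum of $S_v$ over the $rm$ vertices of the paths is therefore at most $C_*rm$, where $C_*$ does not depend on $K_0$.

For $K_0=2C_*$, at least $k/28$ vertices of $Q$ thus lie in $L\cap\Gamma$. By \eqref{eq:trees}, the probability that some connected set of size at most $k$ has this property is at most $kne^{\ell k}2^k\theta^{k/28}$. This is $o(1)$ for small $\theta$.
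\end{proof}

\section{Slow Mixing -- Proof of Theorem \ref{thm:slow}}\label{sec:slow}

The argument is a first moment computation of overlap-gap type; compare \cite{COE,GS}. Let $p=\lambda/(1+\lambda)$. Choose $\xi>0$ with $2p\ge1+3\xi$, and then $\delta\in(0,\xi)$ with $(2\delta/\xi)\log(1+\lambda)\le\xi^2/5$. Put
\[
m=\frac{n\log d}d,\qquad i=\lceil(2-\delta)m\rceil,\qquad j=\lceil(1+\xi)m\rceil,\qquad t=\lceil2\delta m/\xi\rceil .
\]
Frieze \cite{Fri} showed that the independence number of $G(n,d/n)$ is w.h.p.\ $(2+o_d(1))m$. Apply this to the two halves of $V$. For large $d$, we obtain two disjoint independent sets of size $i$.

Consider triples $(I,J,K)$ in which $I$ is independent, $J\subseteq I$, $K\cap I=\emptyset$, the sizes are $i,j,t$, and $e(J,K)=0$. Their expected number is at most
\[
\binom ni2^i\binom nt\Big(1-\frac dn\Big)^{\binom i2+jt}\le\exp\Big(m\log d\,\Big[(2-\delta)-\frac{(2-\delta)^2}2-2\delta+o_d(1)\Big]\Big).
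\]
The bracket is at most $-\delta+o_d(1)$. So w.h.p.\ there is no such triple.

For an independent set $I$ of size $i$, let $\mathcal A_I=\{\eta:|\eta\cap I|\ge j\}$. For $\eta\in\mathcal A_I$, the set $\eta\setminus I$ is contained in a set of fewer than $t\le j$ vertices, determined by $\eta\cap I$. Hence the sets $\mathcal A_I$ for our two disjoint choices of $I$ are disjoint. Fix one with $\mu(\mathcal A_I)\le\frac12$.

We have $pi\ge(1+2\xi)m$. By Hoeffding's inequality, $\PP(\mathrm{Bin}(i,p)\le j)\le e^{-\xi^2m/2}$. The subsets of $I$ alone give $\mathcal A_I$ total weight at least $\frac12(1+\lambda)^i$. The chain can leave $\mathcal A_I$ only from a state with $|\eta\cap I|=j$, and these states have total weight at most $(1+\lambda)^{i+t}e^{-\xi^2m/2}$. So the bottleneck ratio of $\mathcal A_I$ is at most $e^{-\xi^2m/4}$ for large $n$. The conductance bound \cite[Chapter 7]{LP} gives $T_{\rm mix}=e^{\Omega(n)}$. \qed

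\appendix
\section{Structural Properties of $G(n,d/n)$}\label{app}

\begin{lemma}
There is an absolute constant $C$ such that, for every fixed $d>0$, the following hold w.h.p.
\begin{enumerate}
\item[(G1)] The maximum degree is at most $\log n$, and no vertex lies on two cycles of length at most $4$. If $D_0=D_0(d)$ is large, then $|V\setminus V_0|\le\eps n$.
\item[(G2)] For all sets $S,S'$, with $s=\max(|S|,|S'|)$,
\[
\frac d{2n}|S||S'|-C\ell s\le e(S,S')\le\frac{8d}n|S||S'|+C\ell s .
\]
\item[(G3)] If $k\ge C(\ell+d|W|/n)$, then at most $C\ell|W|/k$ vertices have more than $k$ neighbours in $W$.
\item[(G4)] If $z\ge0$ and $|B|\le2\frac nd\ell e^{-z}$, then the edges meeting $B$ have an orientation with out-degrees at most $C(1+\ell/(1+z))$.
\item[(G5)] Let $m\ge n/(1+d)$, and let $Y,W',B$ be disjoint sets of size at most $m$. For every $k$, the set $J_k=\{w\notin Y\cup W'\cup B:\deg_Y(w)=0,\ \deg_{W'}(w)\le k\}$ satisfies $e(B,J_k)\ge\frac d{2n}|B||J_k|-C\ell m$.
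\item[(G6)] For every set $S$, every vector $y$ supported on $S$ and every $\tau\ge1$,
\[
y\tr Ay\ge-C\sum_{u\in S}y_u^2\Big(\tau\ell+\frac{\deg_S(u)+d|S|/n}\tau\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(G1) follows from first moment bounds and the local convergence of $G$ to the Poisson Galton--Watson tree. Below we use that the number of sets of size at most $m$ is at most $(en/m)^m$ for $m\le n$, and at most $e^{\ell m}$ for $m\ge n/(1+d)$.

\emph{(G5).} The set $J_k$ is determined by the edges meeting $Y\cup W'$. Given these edges, $e(B,J_k)$ is binomial with mean $M=\frac dn|B||J_k|$. It falls below $M/2-z$ with probability at most $e^{-z}$. Take a union bound over $m,k,Y,W',B$.

\emph{(G2).} The variable $e(S,S')$ is a sum of independent variables in $[0,2]$. Its mean lies between $M-ds/n$ and $M$, where $M=\frac dn|S||S'|$. The lower bound is trivial for $s\le n/(1+d)$, and otherwise follows as in (G5).

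For $z\ge8M$, Chernoff's bound gives $\PP(e(S,S')\ge z)\le\exp(-\frac z4\log\frac zM)$. Write $e(S,S')=Ds$ and $\beta=ds/n$, so that $M\le\beta s$. A union bound shows that w.h.p.\ every pair with $e(S,S')>8M$ satisfies
\begin{equation}\label{eq:disc}
D\max\{1,\log(D/\beta)\}\le C\log(en/s)\le C\big(\ell+\log(1/\beta)\big).
\end{equation}
This gives $D\le C\ell$ if $\beta\ge e^{-\ell}$, and $D\le C$ otherwise.

\emph{(G3).} By (G2), any set $J$ of at most $|W|$ such vertices has $k|J|\le\frac{8d}n|W||J|+C\ell|W|$. Hence $|J|\le2C\ell|W|/k<|W|$.

\emph{(G4).} Let $S$ be non-empty with $\beta=d|S|/n=4\ell e^{-y}$ for some $y\ge z$, and write $e(S,S)=D|S|$. If $D>32\ell/(1+y)$, then $D>8\beta$ and $\log(D/\beta)\ge(1+y)/4$. In that case \eqref{eq:disc} gives $D\le C(\ell+y)/(1+y)$. So always $D\le D':=C(1+\ell/(1+z))$.

Suppose that some subgraph formed by edges meeting $B$ has minimum degree more than $2D'$. Let $S_1$ and $S_2$ be its vertices inside and outside $B$. If $|S_2|\le|S_1|$, then $S=S_1\cup S_2$ violates the bound just proved. Otherwise, so does $S_1$ together with any $|S_1|$ vertices of $S_2$. Hence we can repeatedly remove a vertex of degree at most $2D'$ and direct its remaining edges away from it.

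\emph{(G6).} We adapt the Kahn--Szemer\'edi argument, as presented in \cite{FO}. Assume $\|y\|_2=1$, and put
\[
N=\max\{|S|,\lceil n/(1+d)\rceil\},\qquad K=\ell+dN/n,\qquad t=\sqrt{K\ell},\qquad\vartheta=t/(N\ell).
\]
Note that $t\le\tau\ell+K/\tau\le C(\tau\ell+d|S|/(n\tau))$. Round each $y_u$, independently and without bias, to an adjacent multiple of $N^{-1/2}$. The resulting vector $z$ is supported on $S$, and $\|z\|_2\le2$. Also $\E z\tr Az=y\tr Ay$ and $\E z_u^2\le y_u^2+1/N$. By (G2), $e(S,S)/N\le CK$. So it suffices to prove
\begin{equation}\label{eq:lattice}
z\tr Az\ge-C(t+\tau\ell)-\frac2\tau\sum_uz_u^2\deg_S(u)
\end{equation}
for all such lattice vectors $z$. For each $N$ there are at most $e^{C\ell N}$ of them.

Call a pair $u\ne v$ \emph{light} if $|z_uz_v|\le\vartheta$. The contribution of the light pairs has mean at least
\[
\frac dn\Big(\big(\textstyle\sum_uz_u\big)^2-4-16/\vartheta\Big)\ge-Ct,
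\]
because $d/(n\vartheta)\le t$. Its variance is at most $Cd/n$, and its summands are bounded by $2\vartheta$. Both $t^2n/d$ and $t/\vartheta$ are at least $N\ell$. By Bernstein's inequality and a union bound, w.h.p.\ the light pairs contribute at least $-Ct$ for all $N$ and $z$.

The edges on which one of $|z_u|,|z_v|$ is at least $\tau$ times the other are covered by the last term of \eqref{eq:lattice}. For the remaining pairs, let $S_i=\{u:2^i\le|z_u|<2^{i+1}\}$. Only indices with $2^{i+j+2}>\vartheta$ and $2^{|i-j|}\le2\tau$ occur. By (G2) and $\sum_i4^i|S_i|\le4$, these pairs contribute in absolute value at most
\[
\sum_{i,j}2^{i+j+2}\Big(\frac{8d}n|S_i||S_j|+C\ell(|S_i|+|S_j|)\Big)\le\frac{Cd}{n\vartheta}+C\tau\ell\le C(t+\tau\ell).
\]
This proves \eqref{eq:lattice}.
\end{proof}

\end{document}
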